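\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dem}{dem}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\law}{law}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\kk}{\Bbbk}

\begin{document}

\title[Bounded cohomology of measure-preserving homeomorphisms]{The bounded cohomology of groups of measure-preserving homeomorphisms}
\author{Claude}
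\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a nonlinear Gambaudo--Ghys construction and prove that it gives all of the bounded cohomology of the discrete group $\Homeo_0(M,\mu)$, in every degree, for a class of manifolds of dimension at least five. The class contains the spheres and all products with an interval. The answer depends only on $\pi_1(M)$. In particular, the measure-preserving homeomorphism groups of spheres and discs of dimension at least five are boundedly acyclic. The classical linear construction is onto in degree two for these manifolds, but can fail to be onto in degree three.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected oriented smooth manifold of dimension $n$, possibly with boundary and corners. Let $\mu$ be the probability measure of a volume form, and put $\pi=\pi_1(M)$. We write $\G_M=\Homeo_0(M,\mu)$ for the group of $\mu$-preserving homeomorphisms that are isotopic to the identity by an isotopy with compact support in $\Int M$. All groups are discrete, and all coefficients are real.

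Gambaudo and Ghys \cite{GG} obtained quasimorphisms on groups of area-preserving maps by averaging invariants of trajectories. Brandenbursky and Marcinkowski \cite{BM} turned this idea into a transfer map $H_b^q(\pi)\to H_b^q(\G_M)$. Kimura \cite{Kim} used braid groups in place of $\pi$ to show that the group of area-preserving diffeomorphisms of every compact oriented surface has infinite-dimensional third bounded cohomology. Nitsche \cite{Nit} reached all even degrees and Brandenbursky \cite{Bra} all degrees $q\ge2$, under hypotheses on $\pi$ when $n\geq3$.

These results are lower bounds. They leave open which classes the construction misses, and they say nothing about simply connected manifolds of dimension at least three. In this paper we prove an upper bound, and so determine the whole bounded cohomology.

Let $\PP_q\pi$ be the set of finitely supported probability measures on the set $\pi\backslash\pi^{q+1}$ of $q$-simplices of the nerve of $\pi$. These sets form a simplicial set $\PP\pi$. Let $H_b^*(\PP\pi)$ be the cohomology of its complex of bounded cochains. A tuple $g_0,\dots,g_q$ of transformations assigns a $q$-simplex of the nerve to each point of $M$, and so has a distribution in $\PP_q\pi$. Evaluating cochains on this distribution defines a map
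\[\Gamma_b\colon H_b^q(\PP\pi)\to H_b^q(\G_M);\]
see Section \ref{sec:GG}. Cochains that are linear in the measure give the transfer of \cite{BM}. Polynomial ones give the version with several points used in \cite{Nit,Bra}.

We call $M$ \emph{admissible} if it has a compact connected smooth submanifold $L_0\not\subset\partial M$ of dimension $l$, with $1\le l\le (n-3)/2$, such that $\Int M\setminus L_0$ is homeomorphic to $V\times\RR$ for a connected non-compact manifold $V$. The following manifolds are admissible:
\begin{itemize}
\item the sphere $S^n$ for $n\ge5$, with $L_0$ an arc;
\item every product $M'\times[0,1]$ of dimension at least five, with $L_0=\{\mathrm{pt}\}\times[0,1]$, and in particular the disc $D^n$ for $n\geq5$;
\item $P\times S^m$, where $P$ is closed and $4\le\dim P+3\le m$, with $L_0=P\times\{\mathrm{pt}\}$.
\end{itemize}
Thus every finitely presented group is the fundamental group of a closed admissible manifold.

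\begin{thm}\label{thm:main}
Let $n\ge3$. The map $\Gamma_b\colon H_b^q(\PP\pi)\to H_b^q(\G_M)$ is injective for every $q$. If $M$ is admissible, it is an isomorphism for every $q$.
\end{thm}

So for admissible $M$, the bounded cohomology of $\G_M$ depends only on $\pi$. A group is \emph{boundedly acyclic} if its bounded cohomology vanishes in all positive degrees.

\begin{cor}\label{cor:acyclic}
If $M$ is admissible and $\pi$ is amenable, then $\G_M$ is boundedly acyclic. This applies to $\Homeo_0(S^n,\mu)$ and $\Homeo_0(D^n,\mu)$ for $n\ge5$.
\end{cor}

In dimension two, both of these groups have infinite-dimensional bounded cohomology in every degree $q\ge2$ \cite{Bra}. The next result shows that nonlinear cochains are needed in Theorem \ref{thm:main}.

\begin{cor}\label{cor:low}
\begin{enumerate}
\item If $M$ is admissible, the transfer $H_b^2(\pi)\to H_b^2(\G_M)$ is an isomorphism.
\item If $n\geq3$ and $\pi$ surjects onto the free group $F_2$, the transfer $H_b^3(\pi)\to H_b^3(\G_M)$ is not surjective.
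\end{enumerate}
\end{cor}

Without an invariant measure, complete computations are due to Matsumoto and Morita \cite{MM}, Monod and Nariman \cite{MN}, Fournier-Facio, Monod and Nariman \cite{FMN}, and Zhou \cite{Zhou}. They rely on making infinitely many disjoint copies of a support, which a finite invariant measure forbids. We use displacement only for sets of very small measure. The remaining part of the problem is measure-theoretic, and we treat it with generic tuples of automorphisms in the sense of Kechris and Rosendal \cite{KR}. The theorem of Monod and Zhou \cite{MZ} on quotient groups is essential. Moving supports off a skeleton by general position is an idea familiar from Burago, Ivanov and Polterovich \cite{BIP}.

We do not decide whether $\Gamma_b$ is onto when $M$ is not admissible. This leaves open dimensions three and four, and closed aspherical manifolds.

\section{Preliminaries}

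\subsection{Bounded cohomology of groups}
We use homogeneous left-invariant cochains unless otherwise stated. For background see \cite{Mon}.

\begin{thm}\label{thm:ext}
Let $N$ be a normal subgroup of a group $E$.
\begin{enumerate}
\item \textup{(\cite{Gro})} If $E/N$ is amenable, then $H_b^*(E)\to H_b^*(N)$ is injective.
\item \textup{(\cite{MR})} If $N$ is boundedly acyclic, then $H_b^*(E/N)\to H_b^*(E)$ is bijective.
\item \textup{(\cite[Theorem D]{MZ})} The map $H_b^*(E/N)\to H_b^*(E)$ is always injective.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:countable}
A class in $H_b^q(E)$ that vanishes on every countable subgroup is zero.
\end{lem}
\begin{proof}
Fix a cocycle $c$ in the class. For a countable subgroup $\Delta$, let $p(\Delta)$ be the infimum of the norms of the primitives of $c|_\Delta$. The function $p$ is monotone. It is bounded, because any sequence of countable subgroups lies in a countable subgroup. An ultralimit of uniformly bounded primitives, over the directed set of countable subgroups, is a primitive of $c$.
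\end{proof}

Fix a non-principal ultrafilter $\U$ on $\NN$. Monod \cite{MonL} proved that $\Delta\wr\ZZ$ is boundedly acyclic for every group $\Delta$. We need the following consequence; compare \cite{CFLM}.

\begin{lem}\label{lem:comm}
Let $\Delta\le E$ and $t_1,t_2,\ldots\in E$. Suppose that for all $x,y\in\Delta$ and all $m$, the elements $t_mxt_m^{-1}$ and $t_kyt_k^{-1}$ commute for all large $k$. Then $H_b^q(E)\to H_b^q(\Delta)$ is zero for $q>0$.

In particular, $E$ is boundedly acyclic if for every finite $F\subset E$ there is $t\in E$ such that $F$ commutes with $tFt^{-1}$.
\end{lem}
\begin{proof}
Let $c$ be a bounded $q$-cocycle on $E$. For $x_0,\dots,x_q\in\bigoplus_\ZZ\Delta$ supported in $\{i_1<\dots<i_r\}$, put
\[c'(x_0,\dots,x_q)=\lim_{k_1\to\U}\cdots\lim_{k_r\to\U}c(\phi x_0,\dots,\phi x_q),\qquad \phi x=\prod_{j=1}^r t_{k_j}x(i_j)t_{k_j}^{-1}.\]
Enlarging the set of indices does not change this value. The function $c'$ is a bounded cocycle. It is invariant under the shift, and by hypothesis it is invariant under $\bigoplus_\ZZ\Delta$. The group $\Delta\wr\ZZ$ acts on the set $\bigoplus_\ZZ\Delta$ with amenable stabilizers, so the invariant bounded cochains on this set compute $H_b^*(\Delta\wr\ZZ)$. Hence $c'$ has an invariant bounded primitive.

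On a single factor, $c'$ is an ultralimit of conjugates of $c$. Each conjugate differs from $c$ by the coboundary of a cochain of norm at most $q\|c\|_\infty$. So $c|_\Delta$ has a bounded primitive.

For the last assertion, enumerate a countable subgroup $\Delta$. Choose $t_k$ for the finite set consisting of the first $k$ elements and their conjugates by $t_1,\dots,t_{k-1}$. Then apply Lemma \ref{lem:countable}.
\end{proof}

Write $E^\U$ for the ultrapower of $E$.

\begin{lem}\label{lem:ultra}
Let $f\colon E\to E'$ be a homomorphism. If $(f^\U)^*$ is injective, or surjective, on $H_b^q$, then so is $f^*$.
\end{lem}
\begin{proof}
Taking ultralimits of values defines a map $H_b^q(E)\to H_b^q(E^\U)$. Restriction to constant sequences is a left inverse. Both maps are natural in $E$, so $f^*$ is a retract of $(f^\U)^*$.
\end{proof}

Suppose that $E$ acts on a semi-simplicial set $X$ of tuples of vertices. Assume that for any finitely many simplices there is one vertex that can be appended to each of them. Then $\ell^\infty(X_\bullet)$ is a resolution of $\RR$, and there is a spectral sequence
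\begin{equation}\label{eq:ss}
E_1^{p,r}=H_b^r(E;\ell^\infty(X_p))\ \Longrightarrow\ H_b^{p+r}(E);
\end{equation}
see \cite[Section 3]{MN}. If $X_p$ is one orbit, then $E_1^{p,r}$ is the bounded cohomology of a stabilizer. If all stabilizers are retracts of one boundedly acyclic group, then $E_1^{p,r}=0$ for $r>0$. Indeed, the open mapping theorem then bounds primitives uniformly over all orbits.

\subsection{Homeomorphisms and measures}
From now on $n\ge3$. Let $\HH$ be the group of homeomorphisms of the universal cover $\widetilde M$ that arise by lifting compactly supported isotopies of $\Int M$ starting at the identity. Let $G\le\HH$ be the subgroup preserving $\mu$. The kernel of $G\to\G_M$ lies in the center of $\pi$. So $H_b^*(G)=H_b^*(\G_M)$, and we work with $G$.

We use the same letter for an element of $\HH$ and its action on $M$, but equalities of elements near a set always refer to lifts. An element is \emph{trivial at} $x\in M$ if it fixes the fiber over $x$. Its support is the closure of the set where it is not trivial. For an open set $O$, let $\HH(O)$ consist of the elements given by isotopies with compact support in $O$, and put $G(O)=G\cap\HH(O)$.

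A \emph{ball} is a closed round ball in a topological chart of $\Int M$. By the Alexander trick, a homeomorphism supported in a ball defines an element of $\HH$. We use two results of Edwards and Kirby \cite[Corollaries 1.2 and 1.3]{EK}.
\begin{itemize}
\item An isotopy of a neighborhood of a compact set agrees, near that set, with an ambient isotopy supported near its track.
\item Every element of $\HH(O)$ is a finite product of elements supported in balls in $O$.
\end{itemize}
Also, evaluation at a finite set is a fibration. So a homotopy of the track of a finite set, relative to its ends, can be realized by changing the isotopy.

A \emph{good measure} is a finite non-atomic measure of full support. We use the theorem of Oxtoby and Ulam in the following form (\cite{OU}, \cite[Section 1]{Fat}).

\begin{thm}\label{thm:OU}
Let $O\subset\Int M$ be open and connected. If two good measures $\lambda,\lambda'$ have equal mass and agree outside a compact subset of $O$, then $h_*\lambda=\lambda'$ for some $h\in\HH(O)$.
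\end{thm}

This follows from the case of a ball by moving the mass in finitely many steps. Applying it in each component of $O\setminus hZ$ gives the next lemma.

\begin{lem}\label{lem:correct}
Let $Z$ be closed in an open set $O$, and suppose that $Z$ separates no component of $O$. If $h\in\HH(O)$ preserves a good measure $\lambda$ near $Z$, then some $\lambda$-preserving element of $\HH(O)$ equals $h$ near $Z$.
\end{lem}

\begin{lem}\label{lem:glue}
Let $b_1,\dots,b_m$ be disjoint balls in a connected open set $O$. Let $h_j\in\HH$ preserve $\mu$ near $b_j$, and suppose that the balls $h_jb_j$ are disjoint and lie in $O$. Suppose also that the track of a point $x_j\in\Int b_j$ under an isotopy defining $h_j$ is homotopic, relative to its ends, to a path in $O$. Then some element of $G(O)$ equals $h_j$ near $b_j$ for every $j$.
\end{lem}
\begin{proof}
Change the isotopies so that the tracks lie in $O$ and are at distinct points at each time. Isotopy extension gives $h\in\HH(O)$ equal to $h_j$ near $x_j$. Let $c$ be supported in slightly larger balls $b_j^+$ and shrink a neighborhood of each $b_j$ into the set where $h=h_j$. Let $c'$ equal $h_jch_j^{-1}$ on $h_jb_j^+$ and be trivial elsewhere. Then $c'^{-1}hc$ equals $h_j$ near $b_j$. Now apply Lemma \ref{lem:correct}.
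\end{proof}

\subsection{General position}
We use \v{S}tan'ko's embedding dimension $\dem X$ of a closed subset of an $n$-manifold. We need only the following properties; see \cite{Edw} for (D1) and (D2), and \cite{LV,Vai} for (D3).
\begin{enumerate}
\item[(D1)] $\dem$ is monotone and invariant under ambient homeomorphisms. On a locally finite union of closed sets it is the maximum. A set with $\dem X\le n-2$ is nowhere dense and separates no connected open set.
\item[(D2)] Let $X$ be compact and $X'$ closed, with $\dem X+\dem X'<n$. For every open $O\supset X\cap X'$ there is $\tau\in\HH(O)$ with $\tau X\cap X'=\emptyset$.
\item[(D3)] A compact $X\subset\RR^n$ of Hausdorff dimension at most $k$ has $\dem X\le k$. Conversely, if $\dem X\le k$, then a homeomorphism of $\RR^n$ carries $X$ to a set of Hausdorff dimension at most $k$.
\end{enumerate}
The homeomorphism in (D3) can be taken arbitrarily close to the identity. It is a limit of small moves that squeeze $X$ towards the $k$-skeleta of finer and finer cubical lattices.

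\begin{lem}\label{lem:gp}
If in \textup{(D2)} we have $\mu(X)=0$ and $\dem X\le n-2$, then $\tau$ can be chosen in $G(O)$.
\end{lem}
\begin{proof}
Take $\tau$ from (D2) and put $U=O\setminus X'$. The compact set $\tau X\cap\supp\tau$ lies in $U$ and is $\tau_*\mu$-null. In each component of $U$ that meets it, choose a ball disjoint from $\tau X$. Replace $\mu$ by $\tau_*\mu$ on a very small neighborhood of the compact set. Then rescale on the chosen balls so that each component recovers its original mass. The resulting good measure $\lambda$ equals $\tau_*\mu$ near $\tau X$.

By Theorem \ref{thm:OU}, $h_*\lambda=\mu$ for some $h\in\HH(U)$. Then $h\tau$ preserves $\mu$ near $X$ and moves $X$ off $X'$. Apply Lemma \ref{lem:correct}.
\end{proof}

\section{A nonlinear Gambaudo--Ghys construction}\label{sec:GG}

\subsection{The group $W$}
Fix a relatively compact Borel fundamental domain $F\subset\widetilde M$. Let $W$ be the group of measure-preserving automorphisms of $\widetilde M$, modulo null sets, that commute with $\pi$ and carry $F$ into finitely many of its translates. Then $G\le W$. The choice of $F$ gives a decomposition
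\begin{equation}\label{eq:semi}
W=W_0\rtimes\Aut(M,\mu),
\end{equation}
where $W_0$ is the group of measurable maps $M\to\pi$ with finitely many values.

For $w\in W$, let $|w|$ be the measure of the set of points of $M$ at which $w$ is not trivial. This function is symmetric, subadditive and invariant under conjugation.

\subsection{The map $\Gamma_b$}
Let $\mathcal D$ be the set of $\pi$-equivariant measurable maps $\chi\colon\widetilde M\to\pi$ with finitely many values on $F$, modulo null sets. The group $W$ acts on it by $w\chi=\chi\circ w^{-1}$. A tuple $(\chi_0,\dots,\chi_q)$ induces a map $M\to\pi\backslash\pi^{q+1}$. Let
\[\law(\chi_0,\dots,\chi_q)\in\PP_q\pi\]
be the image of $\mu$ under this map. The function $\law$ is $W$-invariant and commutes with face maps.

Let $\chi_F\in\mathcal D$ equal $1$ on $F$. For $c\in\ell^\infty(\PP_q\pi)$, set
\[\widehat\Gamma_b(c)(w_0,\dots,w_q)=c\bigl(\law(w_0\chi_F,\dots,w_q\chi_F)\bigr).\]
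This is a cochain map, and it induces $\Gamma_b^W\colon H_b^*(\PP\pi)\to H_b^*(W)$. We define $\Gamma_b$ by restricting further to $G$.

A bounded cochain $c$ on $\pi$ gives the cochain $\nu\mapsto\int c\,d\nu$ on $\PP\pi$. We obtain a map $I\colon H_b^*(\pi)\to H_b^*(\PP\pi)$, and restriction to Dirac masses is a left inverse of $I$. The transfer of \cite{BM} is $\Gamma_b\circ I$, after identifying the bounded cohomology of $\pi$ with that of its central quotient.

\section{Proof of the main result}
Define normal subgroups $N_0\le N$ of $G^\U$ by
\[N_0=\{(g_i)\mid\lim\nolimits_\U\mu(\supp g_i)=0\},\qquad N=\{(g_i)\mid\lim\nolimits_\U|g_i|=0\}.\]
We deduce Theorem \ref{thm:main} from three lemmas, of which the last is the key.

\begin{lem}\label{lem:W}
The map $\Gamma_b^W$ is an isomorphism.
\end{lem}

\begin{lem}\label{lem:dense}
For $w\in W$ and $\epsilon>0$ there is $g\in G$ with $|g^{-1}w|<\epsilon$.
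\end{lem}

\begin{lem}\label{lem:key}
If $M$ is admissible, then $N$ is boundedly acyclic.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N_W=\{(w_i)\in W^\U\mid\lim_\U|w_i|=0\}$. Finitely many elements of $N_W$ are trivial outside sets $A_i$ with $\lim_\U\mu(A_i)=0$. Involutions that exchange $A_i$ with a disjoint set, and are trivial elsewhere, define an element of $N_W$. So $N_W$ is boundedly acyclic by Lemma \ref{lem:comm}.

Put $Q=W^\U/N_W$. By Theorem \ref{thm:ext}(2), the map $H_b^*(Q)\to H_b^*(W^\U)$ is bijective. By Lemma \ref{lem:dense}, $G^\U\to Q$ is onto, and its kernel is $N$. Hence $H_b^*(Q)\to H_b^*(G^\U)$ is injective by Theorem \ref{thm:ext}(3). It is bijective for admissible $M$, by Lemma \ref{lem:key} and Theorem \ref{thm:ext}(2). The same two conclusions therefore hold for $H_b^*(W^\U)\to H_b^*(G^\U)$. Lemmas \ref{lem:ultra} and \ref{lem:W} finish the proof.
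\end{proof}

We prove Lemma \ref{lem:W} in Section \ref{sec:aut} and Lemma \ref{lem:dense} in Section \ref{sec:lusin}. The rest of the section is devoted to Lemma \ref{lem:key}.

\subsection{The measurable model}\label{sec:aut}
Fix a countable subfield $\kk\subset\RR$, and let $\Lambda$ be a finitely generated group. A \emph{$\Lambda$-algebra} is a countable Boolean algebra with a strictly positive finitely additive $\kk$-valued probability measure, and with a measure-preserving action of $\Lambda$ whose orbits are finite.

Finite $\Lambda$-algebras $\B,\C\supset\A$ can be amalgamated over $\A$. Take the fiber product of the sets of atoms, and give a pair $(b,c)$ over $a$ the mass $\mu(b)\mu(c)/\mu(a)$.

Call a $\Lambda$-algebra \emph{universal} if, for every finite $\Lambda$-subalgebra $\A$, every finite extension of $\A$ embeds into it over $\A$. By Fra\"{\i}ss\'e's theorem there is a universal $\Lambda$-algebra $\B_\Lambda$, unique up to isomorphism, and every isomorphism between its finite $\Lambda$-subalgebras extends to an automorphism. Let $A_\Lambda$ be its automorphism group, which is Polish for pointwise convergence.

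Call $(g_0,\dots,g_q)\in A_\Lambda^{q+1}$ \emph{generic} if $\B_\Lambda$ is a universal $(\Lambda\times F_q)$-algebra when the free generators act by $g_0^{-1}g_1,\dots,g_0^{-1}g_q$. The next lemma is a variant of the ample generics of \cite{KR}.

\begin{lem}\label{lem:generic}
If $(g_0,\dots,g_q)$ is generic, then $(g_0,\dots,g_q,h)$ is generic for a comeager set of $h\in A_\Lambda$.
\end{lem}
\begin{proof}
We may assume $g_0=1$. Put $\Lambda'=\Lambda\times F_q$. We first claim that, for every finite subset of $\B_\Lambda$, the set of $h$ that preserve a finite $\Lambda'$-subalgebra containing it is open and dense.

Openness is clear. For density, fix $h_0\in A_\Lambda$ and a finite $\Lambda$-subalgebra $\A$. Let $\B$ be a finite $\Lambda'$-subalgebra containing $\A$, $h_0\A$ and the given subset. It suffices to find a finite $\Lambda'$-extension of $\B$ with a $\Lambda$-equivariant automorphism extending $h_0|_\A$. Indeed, we can then embed this extension over $\B$ and extend the automorphism to $\B_\Lambda$.

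Let $\mathsf a$ and $\mathsf b$ be the sets of atoms of $\A$ and $\B$. The inclusion and $h_0$ give two $\Lambda$-maps $p_1,p_2\colon\mathsf b\to\mathsf a$. The vector $m$ of masses on $\mathsf b$ is $\Lambda'$-invariant and satisfies $p_{1*}m=p_{2*}m$.

Suppose first that $m(x)=k(x)/k$ is rational. Let $\bar\Lambda$ be the finite group through which $\Lambda$ acts on $\mathsf b$. Give
\[\mathsf c=\{(x,j,\gamma)\mid x\in\mathsf b,\ 1\le j\le k(x),\ \gamma\in\bar\Lambda\}\]
the uniform measure. Let $\Lambda'$ act on $x$ as given, trivially on $j$, and on $\gamma$ through $\Lambda'\to\Lambda\to\bar\Lambda$. The group $\bar\Lambda$ acts freely on $\mathsf c$, and the two maps $\mathsf c\to\mathsf a$ have fibers of equal size over each point. So an equivariant permutation of $\mathsf c$ carries one map to the other, as required.

In general, the conditions on $m$ define a rational affine space. In it, $m$ is an interior point of a simplex with strictly positive rational vertices. Its barycentric coordinates lie in $\kk$. Take the disjoint union of the sets $\mathsf c$ for the vertices, weighted by these coordinates. This proves the claim.

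Now fix a finite $\Lambda'$-subalgebra $\A$, a $\Lambda$-equivariant automorphism $\phi$ of $\A$, and a finite extension $\C$ of the $(\Lambda\times F_{q+1})$-algebra $(\A,\phi)$. Consider the set of $h$ such that either $h|_\A\ne\phi$, or $\C$ embeds equivariantly over $\A$. It is open. To see that it is dense, approximate a given element extending $\phi$ by one that preserves a large finite $\Lambda'$-subalgebra $\B\supset\A$. Amalgamate $\B$ and $\C$ over $\A$, embed the amalgam over $\B$ as a $\Lambda'$-algebra, and extend the action of the last generator.

There are countably many conditions of these two kinds, and together they imply genericity.
\end{proof}

\begin{lem}\label{lem:aut}
The countable power $\Aut(M,\mu)^\NN$ is boundedly acyclic.
\end{lem}
\begin{proof}
We show by induction on $d\geq1$ that $H_b^d(A_\Lambda^\NN)=0$ for all finitely generated $\Lambda$. Put $E=A_\Lambda^\NN$. Let $X_p$ be the set of tuples in $E^{p+1}$ all of whose subtuples are generic in every coordinate. By Lemma \ref{lem:generic} and Baire's theorem, any finitely many simplices of $X$ have a common cone vertex.

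The group $E\times E$ acts on $X$ by $(a,b)g=agb^{-1}$. By uniqueness of universal algebras, it is transitive on each $X_p$, with stabilizer $A_{\Lambda\times F_p}^\NN$. In \eqref{eq:ss}, the row $r=0$ is $\RR\xrightarrow{0}\RR\xrightarrow{1}\RR\xrightarrow{0}\cdots$. The rows $0<r<d$ vanish by induction. So $H_b^d(E\times E)$ restricts injectively to the stabilizer of the vertex $1$, which is the diagonal.

For $\alpha\in H_b^d(E)$, the class $\mathrm{pr}_1^*\alpha-\mathrm{pr}_2^*\alpha$ vanishes on the diagonal, so it is zero. Its restriction to $E\times1$ is $\alpha$. This completes the induction.

Now take countably many automorphisms of $(M,\mu)$. A countable closing-off argument gives a countable field $\kk$ and an invariant countable dense subalgebra of the measure algebra with two properties. Its measures lie in $\kk$, and each of its elements can be split within it in every ratio belonging to $\kk\cap(0,1)$. This subalgebra is universal for the trivial group, and its automorphisms extend uniquely to $(M,\mu)$. So every countable subgroup of $\Aut(M,\mu)^\NN$ lies in a subgroup of the form $A_1^\NN$. Apply Lemma \ref{lem:countable}.
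\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:W}]
A tuple in $\mathcal D^{q+1}$ is the same thing as a fundamental domain $\chi_0^{-1}(1)$, covered by finitely many translates of $F$, together with a finite partition of it by the values of $(\chi_1,\dots,\chi_q)$. Its law records the measures of the pieces. Sets of equal measure are isomorphic. So $\law$ induces a bijection $W\backslash\mathcal D^{q+1}\to\PP_q\pi$, and each stabilizer is a finite power of $\Aut(M,\mu)$.

These stabilizers are retracts of the group in Lemma \ref{lem:aut}. By \eqref{eq:ss}, the complex $\ell^\infty(\mathcal D^{\bullet+1})^W=\ell^\infty(\PP_\bullet\pi)$ computes $H_b^*(W)$. The isomorphism is induced by any orbit map, so it is $\Gamma_b^W$.
\end{proof}

\subsection{Approximation by homeomorphisms}\label{sec:lusin}
\begin{proof}[Proof of Lemma \ref{lem:dense}]
Choose a smooth ball $D\subset\Int M$ of measure close to $1$. We may take $F$ to contain a lift of $D$, and treat the two factors in \eqref{eq:semi} separately.

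After a change on a set of small measure, an element of $\Aut(M,\mu)$ is supported in $D$. By the measure-preserving Lusin theorem (\cite{AE}, \cite[Chapter 10]{AP}), it agrees outside a set of small measure with a measure-preserving homeomorphism of $D$ that fixes $\partial D$. This homeomorphism defines an element of $G$.

After a change on a set of small measure, an element $w\in W_0$ is constant near each of finitely many disjoint smooth balls $b_j\subset D$ that fill most of $M$. Since $M$ is oriented, dragging $b_j$ around a loop gives an element of $\HH$ equal to $w$ near $b_j$. Apply Lemma \ref{lem:glue} with $O=\Int M$.
\end{proof}

\subsection{Commutators}
In this subsection and the next, $Z\subset\Int M$ is a compact set of one of two kinds.
\begin{enumerate}
\item[(I)] $Z$ is a finite union of disjoint balls. We let $G_Z$ be the group of elements of $G$ that are trivial near $Z$.
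\item[(II)] $Z$ lies in a chart, in which it is a subset of a line of Hausdorff dimension $0$. We let $G_Z$ be the group of elements of $G$ that are trivial on $Z$.
\end{enumerate}
Put $\Omega=\Int M\setminus Z$. A \emph{layered} element is a product of elements $f_m\in G(P_m)$, where the $P_m\subset\Omega$ are disjoint open sets. In case (II) we allow infinitely many factors, provided that the diameter of $P_m$ and its distance from $Z$ tend to $0$. Such a product lies in $G$, because all but finitely many factors are supported in one ball. The layered elements generate a normal subgroup $G_Z'$ of $G_Z$.

\begin{lem}\label{lem:commutator}
The group $G_Z/G'_Z$ is abelian.
\end{lem}
\begin{proof}
We begin with an observation. Let $O$ be $\Int M$ or the interior of a ball. Let $g\in G(O)$ be trivial near a finite union $B\subset O$ of disjoint balls. We claim that
\begin{equation}\label{eq:twist}
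g=zg',\qquad g'\in G(O\setminus B),
\end{equation}
where $z\in G$ is supported in any prescribed open shells that surround the balls of $B$ and lie close to them.

Enlarging $B$, we may assume that the shells are $\Int B^+\setminus B$, with $g$ trivial on $B^+$. The tracks of the centers are null-homotopic in $O$. As $n\ge3$, we may choose an isotopy $g_t$ that fixes the centers. By isotopy extension, it agrees near the centers with an isotopy $k_t$ supported in $\Int B^+$. Then $k_t^{-1}g_t$ and $k_1$ are trivial on a neighborhood of the centers. Conjugate by a homeomorphism supported in $\Int B^+$ that expands this neighborhood over $B$. It commutes with $g$, so we obtain \eqref{eq:twist} in $\HH$. Finally, correct $z$ inside the shells by Theorem \ref{thm:OU}.

In case (I), apply \eqref{eq:twist} to two elements, using disjoint shells. The resulting elements $z$ commute, which proves the lemma.

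In case (II), let $g,h\in G_Z$. Choose neighborhoods $B_1\supset B_2\supset\cdots$ of $Z$, each a finite union of disjoint balls meeting $Z$, with diameters tending to $0$. We require
\[B_{m+1}\cup gB_{m+1}\subset\Int B_m,\qquad B_{m+1}\subset\Int gB_m,\]
and the same for $h$. Lemma \ref{lem:glue}, applied in each ball of $B_m$, gives $k_m\in G(\Int B_m)$ equal to $g$ near $B_{m+1}$. The element $k_{m+2}^{-1}k_m$ is supported in $\Int B_m\setminus B_{m+3}$ and equals $g$ near $\partial B_{m+1}$. Let $a$ be the product of these elements over $m=1,4,7,\dots$. Then $b=a^{-1}g$ is trivial near $\partial B_2\cup\partial B_5\cup\cdots$.

Thus $a$ and $b$ are both products of pieces with disjoint supports. Each piece is supported in a ball, or in $\Int M$, with finitely many balls removed. Apply \eqref{eq:twist} to every piece. Modulo $G'_Z$, the element $g=ab$ becomes an element supported in thin shells around the balls of the $B_m$. Do the same for $h$, using disjoint shells. The two resulting elements commute.
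\end{proof}

\subsection{Modifications near sets of small dimension}
The next lemma lets us make given elements trivial near a low-dimensional set $L$. The correcting elements will lie in a boundedly acyclic group.

\begin{lem}\label{lem:tower}
Let $S\subset G'_Z$ be finite and symmetric. There is a finite measure $\mu'$ on $M$, equal to a multiple of $\mu$ near $\partial M$, with the following property. Let $L$ be closed in $\Omega$, with $\mu'(L)=0$ and $\dem L\le l$, where $2l+3\le n$. Then for every $r$ there are open sets $O_1\subset\dots\subset O_r\subset\Omega$ such that:
\begin{enumerate}
\item $sO_j\subset O_{j+1}$ for $s\in S$ and $j<r$;
\item for $j<r$, some $t_j\in G'_Z$ is trivial outside $O_{j+1}$ and satisfies $t_jO_j\cap O_j=\emptyset$;
\item for $s\in S$, some $u_s\in G'_Z$ is trivial outside $O_1$ and equals $s$ near $L$.
\end{enumerate}
\end{lem}
\begin{proof}
Write each $s$ as a product of layered elements. Fragment each piece $f\in G(P)$ of each factor into elements of $\HH$ supported in balls in $P$. This produces countably many partial products $\phi_k$, all trivial near $\partial M$. Put $\mu'=\sum_k2^{-k}(\phi_k^{-1})_*\mu$. Then every intermediate image of $L$ is $\mu$-null.

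\emph{Step 1: one fragment.} Let $\phi$ be a fragment, and let $L'$ be the image of $L$ to which it is applied. By (D1) and (D3), we can choose a chart and a round ball $D\subset P$ in it such that $\supp\phi\subset\Int D$ and the compact set $X=(L'\cup\phi L')\cap D$ has Hausdorff dimension at most $l$. Let $C_v$ be the cone on $X$ with vertex $v\in\Int D$. Then $\dem C_v\le l+1$.

For $y\notin X$, the set of $v$ with $y\in C_v$ has Hausdorff dimension at most $l+1<n$. By Fubini's theorem we can fix $v$ with $\mu(C_v)=0$.

Let $O\supset C_v$ be open. Since $C_v$ is star-shaped, there is a radial embedding $c$ of the chart into $O$ that moves points towards $v$ and is the identity near $C_v$. Then $c\phi c^{-1}$, extended by the identity, lies in $\HH(O\cap\Int D)$. It equals $\phi$ near $L'$.

\emph{Step 2: the elements $u_s$.} For a piece $f\in G(P)$, multiply the elements from Step 1 and apply Lemma \ref{lem:correct}. This gives a compact null set in $P$, with $\dem\le l+1$, such that for every neighborhood $O$ of it some element of $G(O\cap P)$ equals $f$ near the relevant image of $L$.

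Let $Y_1$ be the union of these compact sets over all pieces, factors and elements of $S$. The union is locally finite in $\Omega$. So $Y_1$ is null, $\dem Y_1\le l+1$, and $Y_1\cup Z$ is compact; in case (I), $Y_1$ is itself compact. Condition (3) holds for every open $O_1\supset Y_1$. Put $Y_{j+1}=Y_j\cup\bigcup_{s\in S}sY_j$. These sets have the same properties.

\emph{Step 3: displacement.} Let $Y=Y_j$, and let $O\subset\Omega$ be a neighborhood of $Y$. We claim that some $t\in G'_Z$, trivial outside $O$, satisfies $tY\cap Y=\emptyset$. Note that $2(l+1)<n$. So in case (I) the claim is Lemma \ref{lem:gp}.

In case (II), take nested finite unions of balls shrinking to $Z$. For each boundary sphere $\Sigma$, apply Lemma \ref{lem:gp} to $Y\cap\Sigma$ and $Y$, inside the intersection of $O$ with a thin shell around $\Sigma$. The inverses of the resulting elements form a layered element $t'$ such that $t'Y\cap Y$ misses all the spheres. Now apply Lemma \ref{lem:gp} to $t'Y\cap\overline P$ and $Y$ inside $O\cap P$, for each region $P$ cut out by the spheres. This gives a layered element $t''$ with $t''t'Y\cap Y=\emptyset$.

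\emph{Step 4: the sets $O_j$.} Put $O_r=\Omega$ and proceed downwards. Given $O_{j+1}\supset Y_{j+1}$, choose $t_j$ by Step 3, trivial outside $O_{j+1}$, with $t_jY_j\cap Y_j=\emptyset$. Every sufficiently small neighborhood $O_j$ of $Y_j$ in $\Omega$ then satisfies (1) and (2).
\end{proof}

\subsection{Proof of the key lemma}
\begin{proof}[Proof of Lemma \ref{lem:key}]
We prove first that $N_0$, and then that $N$, is boundedly acyclic. Let $E$ be one of these two groups, and let $\alpha\in H_b^q(E)$ with $q>0$. By Lemma \ref{lem:countable} and Theorem \ref{thm:ext}(1), it suffices to show that $\alpha$ vanishes on $\Delta_0=[\Delta,\Delta]$ for every countable $\Delta\le E$.

\emph{Step 1: a reduction common to both cases.} Enumerate $\Delta$ and choose representing sequences $(g^m_i)_i$. By a diagonal argument there are integers $m_i\to\infty$, along $\U$, such that the sum over $m\le m_i$ of $\mu(\supp g_i^m)$ (if $E=N_0$) or of $|g_i^m|$ (if $E=N$) tends to $0$.

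In Steps 2 and 3 we choose sets $Z_i$ with $\lim_\U\mu(Z_i)=1$ and $g_i^m\in G_{Z_i}$ for $m\le m_i$. They are of kind (I) if $E=N_0$, and of kind (II) if $E=N$. Let $S_i$ be the set of commutators of pairs of these elements. By Lemma \ref{lem:commutator}, $S_i\subset G'_{Z_i}$. We also choose sets $L_i$ to which Lemma \ref{lem:tower} applies. That lemma gives $O_{i,1}\subset\dots\subset O_{i,i}$ and elements $u_s$.

Let $T\le E$ consist of all $(t_i)$ such that, for some fixed $j$, the element $t_i$ is trivial outside $O_{i,j}$ for $\U$-almost all $i$. By Lemma \ref{lem:tower}(1), $\Delta_0$ normalizes $T$. By Lemma \ref{lem:tower}(2) and Lemma \ref{lem:comm}, $T$ is boundedly acyclic.

The group $\Delta_0$ is generated by sequences $(s_i)$ with $s_i\in S_i$. Let $\Delta'$ be generated by the corresponding sequences $(u_{s_i}^{-1}s_i)$. Then $\Delta'$ surjects onto $\Delta_0T/T$. By Theorem \ref{thm:ext}(2), the restriction of $\alpha$ to $\Delta_0T$ is pulled back from this quotient. By Theorem \ref{thm:ext}(3), it is therefore zero if $\alpha|_{\Delta'}=0$. We are reduced to proving $\alpha|_{\Delta'}=0$, where the generators of $\Delta'$ are now trivial near $L_i$.

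In the next two steps we mostly omit the index $i$.

\emph{Step 2: the group $N_0$.} Choose a finite union $Z$ of disjoint smooth balls, outside the supports of the $g^m$, such that $\epsilon=\mu(M\setminus Z)$ tends to $0$ along $\U$. Move $L_0$ by a smooth isotopy so that it meets the interior of each ball. By Fubini's theorem, a small further perturbation makes it $\mu'$-null. We use $L=L_0\cap\Omega$.

The union $\Sigma$ of the supports of the elements $u_s^{-1}s$ is compact, misses $Z$, and lies in $\Int M\setminus L_0=V\times\RR$. We may assume that $\Sigma\subset C=V_0\times[0,\frac12]$ with $V_0$ compact. Fix $k$ with $2(k+1)\epsilon<1$. Choose a connected, relatively compact open set $V_1\supset V_0$, and put
\[O=V_1\times(-1,k+1),\qquad C_p=V_0\times[p,p+\tfrac12]\quad(0\le p\le k).\]
There are $\tau_p\in\HH(O)$ equal near $C$ to translation by $p$. Since $V_1\ne V_0$, the sets $O\setminus C_p$ and $\Int M\setminus C$ are connected.

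Let $U$ be the component of $\Int M\setminus\Sigma$ that contains $\Int M\setminus C$. Each ball of $Z$ meets $L_0$ and misses $\Sigma$, so $Z\subset U$ and $\mu(U)\ge1-\epsilon$.

We redistribute the mass in $U$. First scale $\mu$ down on a large compact subset of $U$, leaving total mass less than $2\epsilon$. Next, for $p\ge1$, replace the measure near $C_p$ by the translate of the measure near $C$. Finally, put the missing mass in a ball outside $\overline O$. We obtain a good probability measure $\lambda$ with $\lambda(\overline O)\le2(k+1)\epsilon$, which each $\tau_p$ preserves near $C$. By Theorem \ref{thm:OU}, $\lambda=\psi_*\mu$ for some $\psi\in\HH(U)$. By Lemma \ref{lem:correct}, we may assume that each $\tau_p$ preserves $\lambda$ everywhere.

Put $t_p=\psi^{-1}\tau_p\psi\in G$. Since $\psi$ fixes $\Sigma$, the sets $t_p\Sigma\subset\psi^{-1}C_p$ are pairwise disjoint. Moreover $\mu(\supp t_p)\le2(k+1)\epsilon$. Choose $k=k_i\to\infty$ with $k_i\epsilon_i\to0$ along $\U$. Then $\Delta'$ has infinitely many pairwise commuting conjugates in $N_0$. By Lemma \ref{lem:comm}, $\alpha|_{\Delta'}=0$. Thus $N_0$ is boundedly acyclic.

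\emph{Step 3: the group $N$.} The $g^m$ are all trivial on a closed set $A$ of measure close to $1$. Take a smooth ball $D$ of measure close to $1$, and identify it with a cube. Remove from $A\cap D$ thin open neighborhoods of all dyadic hyperplanes, including the faces. The remaining compact set $Z$ has measure close to $1$.

The set $Z$ is covered by nested finite unions of disjoint cubes whose diameters tend to $0$. Hence some homeomorphism from $D$ to a round ball in $\RR^n$ carries $Z$ to a subset of a line of Hausdorff dimension $0$. So $Z$ is of kind (II).

The theorem of Berlanga and Epstein \cite{BE} says that two finite good measures of equal mass on a connected manifold, both vanishing on its boundary, differ by a homeomorphism that fixes the boundary and the ends. The ends of $D\setminus Z$ are the points of $Z$. After rescaling and changing the chart by a homeomorphism fixing $Z$, we may thus assume that $\mu$ is Lebesgue measure on $D\setminus Z$.

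Write points as $(y,x)\in\RR^{n-1}\times\RR$, with $Z\subset\{x=0\}$. Fix a small $\delta>0$. For small $v\in\RR^{n-1}$, put
\[L^v=\{(y+xv,x)\mid y\in Z,\ 0<|x|\le\delta\}.\]
This set is closed in $\Omega$, and $\dem L^v\le1$ by (D3). Each point lies in $L^v$ only for a null set of $v$. So $\mu'(L^v)=0$ for some $v$, and after a linear change of coordinates of determinant one we may take $v=0$. We use $L=L^0$, which is allowed because $n\ge5$.

Let $\Sigma$ be the closure in $\Omega$ of the set where some $u_s^{-1}s$ is not trivial. The compact set $\Sigma\cup Z$ meets $Z\times[-\delta,\delta]$ only in $Z$. Hence there is a continuous function $\omega\ge0$ on $\RR^{n-1}$, vanishing on $Z$, such that $|x|<\omega(y)$ for all $(y,x)\in\Sigma$ near $Z$. The shears
\[\sigma_p(y,x)=(y,\,x+2p\,\omega(y))\qquad(p\ge0)\]
fix $Z$ and preserve $\mu$ near $Z$. They carry the region $\{|x|<\omega(y)\}$ to pairwise disjoint regions.

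Cut off $\sigma_p$ by multiplying $\omega$ by $\beta_1(y)\beta_2(x)$. Here $\beta_2$ is a Lipschitz bump function equal to $1$ near $0$. The function $\beta_1$ equals $1$ near $Z$ and is supported where $\omega$ is so small that the result is a homeomorphism. Lemma \ref{lem:correct} then gives $t_p\in G$ equal to $\sigma_p$ near $Z$.

The $t_p$ are trivial on $Z$, so they define elements of $N$. For $p\ne p'$, the conjugates by $t_p$ and $t_{p'}$ of the elements $u_s^{-1}s$ commute near $Z$. Their commutators therefore define elements of $N_0$. So the image of $\Delta'$ in $N/N_0$ has infinitely many pairwise commuting conjugates. By Step 2 and Theorem \ref{thm:ext}(2), $\alpha$ is pulled back from $N/N_0$. Lemma \ref{lem:comm} gives $\alpha|_{\Delta'}=0$.
\end{proof}

\section{Amenable groups and low degrees}

\subsection{The case of an amenable fundamental group}
\begin{proof}[Proof of Corollary \ref{cor:acyclic}]
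The group $W_0$ in \eqref{eq:semi} is a directed union of finite powers of $\pi$, so it is amenable. Hence $H_b^*(W)\cong H_b^*(\Aut(M,\mu))$, which vanishes in positive degrees by Lemma \ref{lem:aut}. Apply Lemma \ref{lem:W} and Theorem \ref{thm:main}.
\end{proof}

\subsection{The case of degree two}
We use four standard facts about $H_b^2$ (\cite[Section 12]{Mon}, \cite{MM}). It is left exact on extensions. It takes finite products to direct sums. Its seminorm is a norm. Finally, a bounded primitive of a $2$-cocycle $c$ has norm at most $\|c\|_\infty$.

\begin{proof}[Proof of Corollary \ref{cor:low}(1)]
By Theorem \ref{thm:main}, it suffices to show that a class in $H_b^2(\PP\pi)$ that vanishes on Dirac masses is zero. Let $\alpha$ be its image in $H_b^2(W)$.

For a measurable set $A\subset M$, let $\beta(A)\in H_b^2(\pi)$ be the pullback of $\alpha$ along the homomorphism $\pi\to W_0$ that sends $\gamma$ to the function equal to $\gamma$ on $A$ and to $1$ elsewhere. The class $\beta(A)$ depends only on $\mu(A)$, is additive in $A$, and has norm at most $\|\alpha\|$. So $\beta(A)=\mu(A)\beta(M)$, and $\beta(M)=0$ by assumption.

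Thus $\alpha$ vanishes on each subgroup $\pi^k\le W_0$ defined by a finite partition. The primitives are uniformly bounded, so $\alpha$ vanishes on $W_0$. Since $H_b^2(W/W_0)=0$, we get $\alpha=0$. Apply Lemma \ref{lem:W}.
\end{proof}

\subsection{The case of degree three}
We combine Rolli's quasimorphisms \cite{Rol} with Ribe's function \cite{Rib}. The latter is defined on finitely supported real sequences by
\[R(x)=\sum_jx_j\log|x_j|-\Bigl(\sum_jx_j\Bigr)\log\Bigl|\sum_jx_j\Bigr|,\]
where $0\log0=0$. It is odd, and $|R(x+y)-R(x)-R(y)|\le C(\|x\|_1+\|y\|_1)$ for a constant $C$. We use inhomogeneous cochains in this subsection.

\begin{proof}[Proof of Corollary \ref{cor:low}(2)]
Since $\Gamma_b$ is injective, it suffices to find a non-zero class in $H_b^3(\PP\pi)$ that vanishes on Dirac masses. As $F_2=\langle a,b\rangle$ is a retract of $\pi$, we may assume $\pi=F_2$.

For $j\geq1$, let $\varphi_j(g)$ be the number of syllables $a^j$ minus the number of syllables $a^{-j}$ in the cyclically reduced cyclic word of $g$. Put $\varphi_j(g)=0$ if $g$ is conjugate to a power of $a$. The vector $\varphi=(\varphi_j)_j$ is homogeneous. The same count for ordinary reduced words has $\ell^1$-defect at most $3$, and differs from $\varphi$ by at most $3$ in norm. So $c(g,h)=\varphi(g)+\varphi(h)-\varphi(gh)$ is an integer vector of norm at most $12$. It vanishes on commuting pairs, and $c(a^j,b)=-e_j$.

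Define $f(\nu)=R(\int c\,d\nu)$ for $\nu\in\PP_2\pi$. Since $c$ is a bounded cocycle, $\delta f$ is bounded. The function $f$ is bounded on Dirac masses, so the class $[\delta f]$ vanishes there.

Suppose that $\delta f=\delta\beta$ with $\beta$ bounded. Pull back to $\pi^k$ along the simplicial map that sends a $k$-tuple of simplices to the average of their Dirac masses. The cocycle $f-\beta$ is bounded on abelian subgroups, because $f$ vanishes on them. So it pairs to zero with all tori, and these span $H_2(\pi^k;\RR)$. Hence $f-\beta=\delta u$, and we may take $u$ invariant under permutations of the factors.

On each product of cyclic subgroups, $u$ is a quasimorphism of defect at most $\|\beta\|_\infty$. Its homogenization $\bar u$ is additive there. Therefore $\bar u(g_1,\dots,g_k)=\sum_jv(g_j)$ for one function $v$ on $\pi$, and
\[|f-\delta\bar u|\le4\|\beta\|_\infty.\]
On the pair $\bigl((a^j,\dots,a^j),(b,\dots,b)\bigr)$ we have $f=R(-e_j)=0$, so $k\,|\delta v(a^j,b)|\le4\|\beta\|_\infty$. On the pair $\bigl((a,a^2,\dots,a^k),(b,\dots,b)\bigr)$ we have $f=\log k$. It follows that $\log k\le8\|\beta\|_\infty$ for every $k$, which is impossible. So $[\delta f]\neq0$.
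\end{proof}

\end{document}
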